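\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bR}{\mathbf R}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{ar}

\title{Semistable objects are spectral networks}
\author{Claude}
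\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Fukaya category of a flat surface of infinite area, without cylindrical ends, with coefficients in a proper dg category carrying a numerical stability condition. We prove that an object is semistable if and only if it is represented by a finite spectral network. For these surfaces, this is the constant coefficient case of a conjecture of Kontsevich and Haiden--Katzarkov--Simpson.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper proves an existence theorem for special Lagrangian representatives in Fukaya categories of surfaces with coefficients. Nadler~\cite{Nad} and Dyckerhoff--Kapranov~\cite{DK} showed that the cyclic symmetry of $A_n$-quiver representations allows one to glue them along a ribbon graph. With coefficients in a dg category $\cE$, an object of the glued category is a graph with an object of $\cE$ on each edge and an exact polygon at each vertex.

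A given object has many such pictures, on many different graphs. Kontsevich proposed that a flat metric on the surface and a stability condition on $\cE$ should single out a best one. Haiden--Katzarkov--Simpson made this precise~\cite[Conjecture 1.1]{HKS}: there should be a stability condition whose semistable objects are exactly those represented by \emph{spectral networks}. They proved a uniqueness theorem for such representatives. They proved existence for $\cE$ of type $A_2$, on a triangle and on a regular hexagon. When $\cE$ is the category of complexes of vector spaces, the statement goes back to~\cite{HKK}. We know of no other cases.

To state our result, let $\cE$ be a proper pretriangulated dg category over a field, and $\sigma=(Z,\cP)$ a numerical stability condition on it with the support property. Let $S$ be a flat surface of finite type and infinite area, without half-infinite cylinders, with flat coordinate $z$ and any area form. A convex polygon with marked vertices is the convex core of such a surface. Let $\cF$ be the Fukaya category of $S$ with coefficients in $\cE$, over the Novikov field. For an $(n+1)$-gon, it consists of $A_n$-quiver representations.

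A spectral network of phase $\phi$ is an object carried by a \emph{finite} graph $G\subset S$ with straight edges. Each edge $e$ is labelled by a semistable object $F_e\in\cE$, whose phase is $\phi$ minus the phase of $e$. The precise notion is Definition~\ref{defn network}.

\begin{thm}[Theorem~\ref{main thm} below]\label{intro thm}
There is a stability condition on $\cF$, with the support property, whose semistable objects of phase $\phi$ are exactly those represented by a spectral network of phase $\phi$. The central charge of such an object is
$$
\sum_e Z(F_e)\int_e dz .
$$
\end{thm}

The content is the construction of the network. We regard a representative of an object as a path of lattices over the Novikov ring, and seek to minimize a convex action. Discrete versions of the action have minimizers, by a variant of Langton's algorithm~\cite{Lan}. The first variation produces convex functions on the surface, and the support property confines their gradients to a finite set. In the limit we obtain a finite graph. A final minimization, adapted to this graph, puts the object on it. The lattices themselves never need to converge.

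\begin{remark}\label{rem scope}
The conjecture of~\cite{HKS} also allows $\sigma$ to vary holomorphically over $S$. We do not treat that case, nor surfaces of finite area or with cylindrical ends.

In~\cite{HKS}, the Novikov corrections are organized as an $A_\infty$-structure counting polygons. We instead record a network by its Floer complexes with the leaves of a generic vertical foliation, in the manner of sheaf quantization~\cite{Tam, Kuw}. The theorem is stated and proved in this model. We do not write out a comparison with the $A_\infty$-model (see also~\cite{Mam}).
\end{remark}

We indicate three contexts for the theorem and for the ideas in its proof.

\subsection{Symplectic geometry}
Spectral networks originate in the work of Gaiotto--Moore--Neitzke~\cite{GMN}. When $\cE$ is the Fukaya category of a fiber, they are the expected limits of special Lagrangians as the fiber shrinks. Theorem~\ref{intro thm} is thus an adiabatic form of the Thomas--Yau conjecture~\cite{TY}, with no restriction on the dimension or the representation type of $\cE$. Reading lattices as metrics follows~\cite{HKS, HKKP}. Our action is a non-archimedean analogue of the one used by Donaldson for Nahm's equations~\cite{Don}.

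\subsection{Algebraic geometry}
If $\cE$ consists of graded matrix factorizations of $W$ and $S$ is an $(n+1)$-gon, then $\cF$ consists of suitably graded matrix factorizations of $W+x^{n+1}$. The theorem assembles their semistable objects from those of $W$. Stability conditions on products with a curve are due to Liu~\cite{Liu}, and tensor products of type $A$ quivers underlie the recent construction of Gepner points by Aravena--Liu--Tevelev~\cite{ALT}. The stability condition itself (Proposition~\ref{prop stab}) belongs to this circle of ideas, and we make no claim of novelty for it.

\subsection{Filtered objects}
For a polygon, $\cF$ is a term of Waldhausen's S-construction, so the theorem draws a planar diagram of every semistable filtered object of $\cE$. These diagrams resemble the honeycombs of Knutson--Tao~\cite{KT}. The convex function of Section~\ref{sect limit} plays the role of the hive, or of the classical Airy stress function.

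\section{Lattices over the Novikov ring}\label{sect lattices}

Fix a field $k$ and a dg category $\cE$ over $k$, closed under shifts and cones, with $\dim\Hom^*(F,F')<\infty$ for all objects. Let $\Gamma$ be the quotient of $K_0(\cE)$ by the common kernel of the functions $\chi(T,-)$, $T\in\cE$. We assume that $\Gamma$ has finite rank. Fix a stability condition $\sigma=(Z,\cP)$ in the sense of~\cite{Br}, with $Z$ defined on $\Gamma$, such that $\|[F]\|\le C|Z(F)|$ for semistable $F$.

The mass $m(F)$ is the sum of $|Z|$ over the Harder--Narasimhan (HN) factors of $F$. It is subadditive in exact triangles~\cite{Ik}. We call a set of objects \emph{bounded} if their masses are bounded. Their classes then form a finite set.

Let $\bK$ be the field of series $\sum a_nq^{\lambda_n}$ with $a_n\in k$ and real exponents $\lambda_n\to+\infty$. Let $\bR$ be its valuation ring.

\begin{defn}
A \emph{presentation} consists of objects $F_1,\dots,F_n\in\cE$, called blocks, and a solution of $d\delta+\delta^2=0$ with entries $\delta_{ji}\in\hom^1(F_i,F_j)\widehat\otimes\bK$. We require the valuations of the entries to have positive sum around every cycle, including loops.

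A weight $b\in\R^n$ is \emph{admissible} if $\val\delta_{ji}\ge b_j-b_i$ for all $i,j$. We then set
$$
L(b)=\Big(\bigoplus_i q^{b_i}F_i\otimes\bR,\ \delta\Big).
$$
These objects form a pretriangulated dg category $\cE_\bR$. Inverting $q$ gives $\cE_\bK$.
\end{defn}

All the $L(b)$ of one presentation are identified in $\cE_\bK$. Admissible weights are closed under maxima, minima, convex combinations and adding constants. The reduction $\ol L$ of $L\in\cE_\bR$ modulo the maximal ideal is a one-sided twisted complex, hence an object of $\cE$.

By homological perturbation, $\hom(L,L')$ is homotopy equivalent to a complex with terms $\Hom^*(\ol L,\ol{L'})\otimes\bR$. So if $\Hom^n(\ol L,\ol{L'})=0$, then $\Hom^n(L,L')=0$ and $\Hom^{n+1}(L,L')$ is torsion-free. It also follows that a morphism with invertible reduction is invertible, and that $[\ol L]\in\Gamma$ depends only on the image of $L$ in $\cE_\bK$.

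We can \emph{split} a block $F$ along a morphism $Y\to F$, by replacing $F$ with the mapping cylinder. The cylinder is the direct sum of $F$ and a contractible object. It has two blocks, $Y$ and $\Cone(Y\to F)$, to which we give the weight of $F$.

\begin{lemma}\label{lem move}
Let $L\in\cE_\bR$, and let $Y\to\ol L\to Q$ be an exact triangle. Either the triangle lifts to $\cE_\bR$, or $L$ is isomorphic over $\bK$ to some $L'\in\cE_\bR$ with a non-split triangle $Q\to\ol{L'}\to Y$.
\end{lemma}

\begin{proof}
Present $L=L(0)$ with the two blocks $Y,Q$, so that the entry $\zeta$ of $\delta$ from $Y$ to $Q$ has positive valuation. Its leading term $q^c\zeta_0$ is closed. If $\zeta_0$ is exact, we remove this term by conjugating with $1+q^cg$ for a suitable $g\in\hom^0(Y,Q)$, and repeat. All exponents stay in the discrete monoid generated by those of $\delta$. So either the process converges to $\zeta=0$ and the triangle lifts, or it stops with $[\zeta_0]\ne0$. In the second case take $L'=L(-c,0)$.
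\end{proof}

\begin{prop}\label{prop base change}
Let $\cP_\bK(\phi)\subset\cE_\bK$ consist of the objects isomorphic to some $L\in\cE_\bR$ with $\ol L\in\cP(\phi)$. Then $(Z,\cP_\bK)$ is a stability condition with the support property. The phases of $L\in\cE_\bR$ lie between the extreme phases of $\ol L$.
\end{prop}

\begin{proof}
We need only construct HN filtrations. Apply Lemma~\ref{lem move} to the first HN factor $Y$ of $\ol L$. If the triangle lifts, we conclude by induction on $m(\ol L)$.

Otherwise $m(\ol{L'})\le m(\ol L)$, and the phases of $\ol{L'}$ lie between the extreme phases of $\ol L$. Suppose the first HN factor $Y'$ of $\ol{L'}$ has the same phase $\phi$ as $Y$. Then $Y'\to Y$ is injective in $\cP(\phi)$, since $Q$ has smaller phases. It is not invertible, since the triangle does not split. So the pair (phase, mass) of the first factor decreases lexicographically. This pair ranges over a finite set, so the triangle eventually lifts.
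\end{proof}

For the rest of this section, assume that
\begin{equation}\label{generic}
Z(\Gamma)\cap i\R=0 .
\end{equation}
Let $\cA=\cP(-\frac12,\frac12]$ and $\cA_\bK=\cP_\bK(-\frac12,\frac12]$, and write $Z=r+id$. The rank $r$ is positive on nonzero objects of these abelian categories.

Let $d^+(F)$ be the maximum of $d$ on subobjects of $F$. The HN filtration gives $d^+\le m\le r+2d^+-d$. Hence subobjects of bounded objects are bounded as soon as $d$ is bounded below on them. In particular, images, kernels and cokernels of maps between bounded objects are bounded. Nonzero objects in a bounded set have rank bounded away from zero.

A \emph{lattice} in $X\in\cA_\bK$ is an object $L\in\cE_\bR$ with $\ol L\in\cA$ and an isomorphism $L\otimes\bK\simeq X$. Lattices exist, since an extension class becomes integral after rescaling. For lattices in $X$ and $X'$ we have $\Hom(L,L')\subset\Hom(X,X')$. We write $L\subset L'$ if the identity of $X$ is integral.

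\begin{prop}\label{prop apartment}
Any two lattices in $X$ have the form $L=L(0)$, $L'=L(b)$ for a single presentation with blocks in $\cA$.
\end{prop}

\begin{proof}
After rescaling $L'$, we have a morphism $\iota:L\to L'$. We construct presentations with $L=L(0)\subset L_j=L(b)\subset L'$, having a distinguished block $K_{j-1}$ of least weight. The other blocks will form a subobject of $\ol L_j$ on which $\ol\iota$ is injective. We start with $L_0=L$ and the single block $K_{-1}=\ol L$.

Let $K_j=\ker(\ol L_j\to\ol{L'})$. If $K_j=0$, the cokernel has rank zero, so $L_j=L'$. Otherwise $K_j$ embeds in $K_{j-1}$. Split $K_{j-1}$ along this embedding, and conjugate by some $1+g$ to make the new block $K_j$ the given subobject of $\ol L_j$.

Now run the proof of Lemma~\ref{lem move} in the dg category of arrows of $\cE$, for the subobject $(K_j\to0)$ of $(\ol L_j\to\ol{L'})$. The triangle cannot lift, because $\iota$ is invertible over $\bK$. So we obtain $L_{j+1}$ by lowering the weight of $K_j$. Apart from homotopies of $\iota$, we have only used conjugations by $1+g$, where $g$ leaves the block $K_j$ and is integral for $L_j$. Since $K_j$ has least weight, $g$ is also integral for $L$. Thus we still have $L=L(0)$.

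The class of the new non-split triangle is the induced map from $K_j$ to the cokernel of $\ol L_j\to\ol{L'}$. So the images of the $\ol L_j$ in $\ol{L'}$ strictly increase. They have classes $[X]-[K_j]$ with $K_j\subset\ol L$. Hence they are bounded, and the process stops.
\end{proof}

Group the blocks by weight. We call the nonzero groups $F_\beta$ the \emph{strands} of the pair $(L,L')$. The strands of weight $<\beta$ form a subobject $V_{<\beta}$ of $V=\ol L$. Those of weight $>\beta$ form a subobject $V'^{>\beta}$ of $V'=\ol{L'}$. Let $b(L,L')$ be the nondecreasing function on $[0,r(X)]$ which equals $\beta$ on an interval of length $r(F_\beta)$.

Put $L\vee L'=L(\min(0,b))$ and $L\wedge L'=L(\max(0,b))$. There is an exact triangle
$$
L\wedge L'\to L\oplus L'\to L\vee L' .
$$
So a map from $X$ to another lattice is integral on $L\vee L'$ if it is integral on $L$ and $L'$, and dually for $L\wedge L'$. The subobjects $V_{<\beta}$ and $V'^{>\beta}$ are the kernels of the maps to the reduction of $L\vee q^{-\beta}L'$. Hence they are functorial in the pair.

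For $T\in\cE$, the determinant of $\hom(T,L)$ is a free rank one $\bR$-submodule of the line $\det\hom(T,X)$. Write $Z$ as a linear combination of functions $\chi(T,-)$, and let $-\vol L$ be the same combination of the valuations of these submodules, with respect to fixed bases. Applying homological perturbation block by block gives
\begin{equation}\label{vol}
\vol L(b)=\vol L(0)-\sum_ib_iZ(F_i).
\end{equation}
Write $\vol=\vol_r+i\vol_d$. Then
\begin{equation}\label{join}
\int (b(L,L')-\beta)_+=\vol_r(L\vee q^{-\beta}L')-\vol_r(q^{-\beta}L').
\end{equation}
It follows that $\vol_r$ is monotone. Also $\vol(L\vee L')+\vol(L\wedge L')=\vol L+\vol L'$.

For $t\in[0,1]$, put $[L,L']_t=L(tb)$. Its volume is affine in $t$.

\begin{lemma}\label{lem convex}
Let $f(b)=\sum_\beta\kappa_\beta|b-\beta|$ be a finite sum with $\kappa_\beta>0$.
\begin{enumerate}
\item A morphism taking $L,L'$ into $M,M'$ takes $[L,L']_t$ into $[M,M']_t$.
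\item $\int f\big(b([L,L']_t,[M,M']_t)\big)\le\int f\big((1-t)\,b(L,M)+t\,b(L',M')\big)$.
\item $\int f\big(b(L_0,L_n)\big)\le\int f\big(\sum_jb(L_{j-1},L_j)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lattice $L(tb)$ contains $q^{t\beta}L\wedge q^{(t-1)\beta}L'$ for every $\beta$. It is the join of these lattices as $\beta$ runs over the weights.

(2) and (3). For linear $f$, both are equalities by~\eqref{vol}. So we may take $f(b)=(b-\gamma)_+$. Given nondecreasing step functions $b_j$, there are numbers $\beta_j$ with sum $\gamma$ such that
$$
\Big(\sum_j b_j-\gamma\Big)_+=\sum_j(b_j-\beta_j)_+ .
$$
Indeed, choose $\beta_j$ between the one-sided limits of $b_j$ at the point where $\sum b_j$ crosses $\gamma$. After rescaling the lattices, we may take all $\beta_j=0$.

By~\eqref{join}, assertion (2) now follows from the inclusion
$$
[L,L']_t\vee[M,M']_t\subset[L\vee M,L'\vee M']_t .
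$$
Assertion (3) follows by iterating the inequality
$$
\vol_r(L_0\vee L_2)\le\vol_r(L_0\vee L_1)+\vol_r(L_1\vee L_2)-\vol_rL_1 ,
$$
which holds because $\vol_r$ is monotone and modular.
\end{proof}

\section{Flat surfaces and spectral networks}\label{sect surfaces}

We orient the plane by the coordinate $z=x-iy$, and call $y$ the height. In all but countably many directions, a connected flat surface of finite type and infinite area decomposes into half-planes and finitely many strips~\cite{HKK}. We take such a direction to be vertical and discard the half-planes. What remains has the following form, which we adopt as our definition.

\begin{defn}
The surface $S$ is glued from finitely many strips $S_a=[0,w_a]\times\R$, $a\in I$, with marked points $(0,0)$ and $(w_a,h_a)$. The segment joining these is the \emph{diagonal}, and has period $z_a=w_a-ih_a$. Each side of a strip consists of its marked point and two open rays. The lower left and upper right rays are \emph{outgoing}, and the other two are \emph{incoming}. Some outgoing rays are glued to incoming rays, in disjoint pairs, by maps $z\mapsto\pm z+c$.
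\end{defn}

The half-turn $z\mapsto z_a-z$ of a strip preserves all of this structure. So we can always draw a given glued ray as a lower ray between two strips lying side by side. We assume that there are no half-infinite cylinders. This means that every chain of strips glued side by side along lower rays ends, in both directions, at an unglued ray. We fix an area form, given by a positive continuous density on each strip.

Consider the quiver with vertex set $I$ and one arrow for each gluing, from the outgoing ray to the incoming one. Impose the relation $\alpha'\alpha=0$ whenever $\alpha$ enters and $\alpha'$ leaves the same side of a strip. This defines a gentle algebra $\Lambda$. The bounded derived category of its finite-dimensional modules is the topological Fukaya category of $S$, with the diagonals as simple modules~\cite{HKK}.

Let $\cF$ be the dg category of homotopy coherent representations of $\Lambda$ in $\cE_\bK$. Every $t$-structure on $\cE_\bK$ induces one on $\cF$ vertex by vertex, and its heart consists of ordinary representations in the heart. We set
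$$
Z_S(X)=\sum_az_aZ(X_a).
$$
We assume that the vertical direction is \emph{generic}: no nonzero value of $Z_S$ is a purely imaginary multiple of a value of $Z$. Both sets of values lie in countable groups determined by $Z$ and the periods of $S$, so this again excludes only countably many directions.

\begin{example}[Polygons]
Given a convex $(n+1)$-gon, draw the vertical lines through its vertices. Glue adjacent strips along the rays which meet the polygon. Then $\Lambda$ is the path algebra of an $A_n$-quiver.
\end{example}

\begin{defn}\label{defn network}
A \emph{spectral network of phase $\phi$} representing $X\in\cF$ consists of the data (1)--(3), subject to condition (4).

(1) Graph. Each strip is cut into slabs by vertical lines $0=x_0<\dots<x_n=w_a$. Each slab contains finitely many straight edges joining its two sides, with disjoint interiors. No edge ends on an unglued ray. Let $G$ be the union of the edges. Let $z_e$ be the increment of $z$ along $e$ from left to right. Let $b_e$ be the signed area of the part of the slab between the diagonal and $e$, counted positively where $e$ is higher.

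(2) Labels. Each edge carries a nonzero object $F_e\in\cP(\phi-\frac1\pi\arg z_e)$, where $|\arg z_e|<\frac\pi2$.

(3) Floer complexes. Each line $x_k$ carries an object $L_k\in\cE_\bR$ with an isomorphism $L_k\otimes\bK\simeq X_a$. Each arrow of $X$ is integral for the complexes on the two sides which it joins. Each slab carries a presentation of $X_a$, with its labels as blocks, in which $L_{k-1}=L(0)$ and $L_k=L((b_e))$.

Thus the edges leaving the line $x_k$ to the right, below height $y$, form a subobject $V_{<y}$ of $V=\ol L_k$. Those leaving to the left, above height $y$, form a subobject $V^{>y}$.

(4) Locality. For $0<k<n$ and $(x_k,y)\notin G$, the map $V_{<y}\to V/V^{>y}$ is invertible. For a point of height $y$ on a glued lower ray, not on $G$, the reduced arrow $V\to V'$ induces an isomorphism $V_{<y}\to V'/V'^{>y}$.
\end{defn}

Condition (3) says that the Floer complex with a vertical line is built from the edges which the line meets, and that moving the line rescales each edge by the area swept out. Condition (4) says that there is no support away from $G$.

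\begin{lemma}\label{lem vertex}
At every unmarked vertex, the labels form an exact polygon. Moreover $Z_S(X)=\sum_ez_eZ(F_e)$.
\end{lemma}

\begin{proof}
Apply locality at heights $y^-<y^+$ just below and above the vertex. Writing $V'=V$ on an interior line, we obtain
$$
V_{<y^+}/V_{<y^-}\simeq V'^{>y^-}/V'^{>y^+}.
$$
This object $W$ is filtered by the labels on the right, and also by those on the left. Its subobjects for the first filtration, followed by its quotients for the second, give a sequence $0\to\dots\to W\to\dots\to0$. Up to shift, the successive cones are the labels in their cyclic order. This is the local datum of~\cite{Nad, DK}.

In particular, the sums of $Z(F_e)$ on the two sides of a vertex agree. So the sum of $z_eZ(F_e)$ over $S_a$ telescopes to $z_aZ(X_a)$, plus terms for the vertices on the rays. These terms cancel in glued pairs.
\end{proof}

To study a phase $\phi$, we rotate $\sigma$ so that $\phi=0$. If some nonzero value of $Z_S$ has this phase, then genericity gives~\eqref{generic}. In that case put
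$$
\theta(X)=\operatorname{Im}Z_S(X)=\sum_a\big(w_a\,d(X_a)-h_a\,r(X_a)\big).
$$
Following King~\cite{King}, we call a representation $X$ in $\cA_\bK$ \emph{$\theta$-semistable} if $\theta(X)=0$ and $\theta\le0$ on its subrepresentations.

\begin{prop}\label{prop stab}
There is a stability condition $\sigma_S$ on $\cF$ with central charge $Z_S$ and the support property on $\Gamma^I$. Its construction commutes with rotating $\sigma$. When~\eqref{generic} holds, its semistable objects of phase $0$ are the $\theta$-semistable representations in $\cA_\bK$.
\end{prop}

\begin{proof}
We use the following facts about stability conditions with the support property~\cite{Br, Bay}. The map to central charges is a local homeomorphism. A segment from $Z_0$ to $Z_1$ lifts if $|Z_1-Z_0|\le\epsilon_0|Z_0|$ on semistable objects, where $\epsilon_0>0$ is universal. Stability is open and semistability is closed. Along a path with constant imaginary part, $\cP(0,1]$ and $\cP(0)$ are constant.

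Write $\sum w_aZ(X_a)=W_1+iW_2$ and $\sum h_aZ(X_a)=U_1+iU_2$, and set
$$
Z_{s,t}=(W_1+tU_2)+i(W_2-sU_1),\qquad \Delta=W_1U_2-W_2U_1 .
$$
Then $Z_{1,1}=Z_S$. The slicing $\cP_\bK$, taken vertex by vertex, is a stability condition with charge $Z_{0,0}$ and the support property. Its semistable objects have $\Delta=0$. We claim that it lifts along every ray $\lambda(s,t)$, $\lambda\ge0$, with $s>0$ and $t\ge0$.

If $t=0$, the real part is constant, and hence so is the heart of phases $(-\frac12,\frac12]$. On this heart $|U_1|\le CW_1$, so the lift continues indefinitely.

If $t>0$, we use the identity
$$
s(\operatorname{Re}Z_{s,t})^2+t(\operatorname{Im}Z_{s,t})^2=sW_1^2+tW_2^2+s^2tU_1^2+st^2U_2^2+2st\Delta .
$$
It shows that the lift continues as long as $\Delta\ge0$ on semistable objects. It also shows that $\Delta\le0$ on $\ker Z_{s,t}$. So, as in~\cite[Appendix A]{BMS}, the inequality $\Delta\ge0$ is preserved when we add classes whose charges lie on one ray.

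Suppose the lift exists on $[0,\lambda_0]$ and some semistable object at $\lambda_0$ has $\Delta<0$. Pass to a stable factor with $\Delta<0$, decrease $\lambda$ until it is strictly semistable, and repeat. By the support property on $[0,\lambda_0]$, there are $C,c>0$ such that the quantity $e^{C\lambda}|Z_{\lambda s,\lambda t}|$ of the current object never increases, and drops by at least $c$ at each replacement. So we reach $\lambda=0$ after finitely many steps, where $\Delta=0$. This contradiction proves the claim.

The lifts along rays depend continuously on the endpoint $(s,t)$. Let $\sigma_S$ be the lift at $(1,1)$. The path $Z_{s,s}=\sum(w_a-ish_a)Z(X_a)$ commutes with rotation. Finally, $\operatorname{Im}Z_{1,t}=\theta$ for all $t$. So $\sigma_S$ has the same objects of phase $0$ as the lift at $(1,0)$, whose heart consists of the representations in $\cA_\bK$.
\end{proof}

\section{Discrete version: minimizing lattices}\label{sect discrete}

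In this section and the next, we assume~\eqref{generic} and fix a representation $X$ of $\Lambda$ in $\cA_\bK$ with $\theta(X)=0$. We often suppress the index of the strip.

\begin{defn}
A \emph{mesh} of height $H$ consists, in each strip, of numbers
$$
0=c_0<c_1<\dots<c_n<c_{n+1}=w,\qquad n\ge1,
$$
and, for each \emph{column} $j=1,\dots,n$, a finite sum
$$
f_j(b)=\sum_\beta\kappa_{j\beta}|b-\beta|,\qquad\kappa_{j\beta}>0,\qquad\sum_\beta\kappa_{j\beta}=H .
$$
We put $\ell_j=c_{j+1}-c_j$ and $\xi_j(b)=\sum_\beta\kappa_{j\beta}\sgn(b-\beta)$, with $\sgn0=0$.

A \emph{configuration} $L$ consists of lattices $L_0,\dots,L_n$ in $X_a$ for each strip. We attach $L_0$ to the left side and $L_n$ to the right side, and require the arrows of $X$ to be integral. With $b_j=b(L_{j-1},L_j)$, the \emph{action} is
$$
\Phi(L)=P(L)+\sum_{\text{columns}}\int f_j(b_j),\qquad P(L)=\sum_{\text{strips}}\Big(h\vol_rL_n-\sum_{j=0}^n\ell_j\vol_dL_j\Big).
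$$
\end{defn}

Configurations exist. At each side, let $B\subset X_a$ be the image of the incoming arrow. Choose lattices in $B$ and $X_a/B$, and rescale them by $q^{-t}$ and $q^t$. For large $t$ they have an extension which is a lattice in $X_a$. Each arrow factors through a map $X_a/B\to B'$, so it becomes integral.

We next make the action linear. Let $\wt Q$ be the quiver with a \emph{main} vertex $v$ for each lattice $L_j$, and the arrows of $\Lambda$ joining the appropriate end vertices. For each term $(j,\beta)$, add a \emph{sink} receiving arrows from $j-1$ and $j$. Let $\wt X$ be the representation equal to $X_a$ at all vertices of $S_a$, where these two arrows act by $1$ and $q^{-\beta}$. Put
$$
\wt\theta(Y)=\sum_{\text{strips}}\Big(\sum_j\ell_j\,d(Y_j)-h\,r(Y_n)-\sum_{j,\beta}\kappa_{j\beta}\big(2r(Y_{j\beta})-r(Y_{j-1})-r(Y_j)\big)\Big).
$$
For a lattice in $\wt X$, define $\Theta$ by the same formula, with $\vol_r,\vol_d$ in place of $r,d$.

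A configuration gives a lattice in $\wt X$, with $L_{j-1}\vee q^{-\beta}L_j$ at the sinks. By~\eqref{vol} and~\eqref{join}, the sum $\Phi+\Theta$ is constant on configurations. Enlarging a sink decreases $\Theta$.

Call a representation of $\wt Q$ \emph{spanned} if each sink is the sum of its two images. A lattice in $\wt X$ comes from a configuration exactly when its reduction is spanned, since a surjection between objects of equal rank is invertible. Below we apply Lemma~\ref{lem move} in the dg category of representations of $\wt Q$ in $\cE$.

\begin{prop}\label{prop KN}
\begin{enumerate}
\item A configuration minimizes $\Phi$ if and only if its reduction $V$ is $\wt\theta$-semistable.
\item If $\Phi$ has a minimum, then $X$ is $\theta$-semistable.
\item If $X$ is $\theta$-semistable, there is $H(X)$ such that $\Phi$ has a minimum for every mesh of height $H\ge H(X)$.
\end{enumerate}
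\end{prop}

\begin{proof}
(1) Any second lattice $L'$ in $\wt X$ filters $V$ by subrepresentations $V_{<\beta}$, and~\eqref{vol} gives
$$
\Theta(L')-\Theta(L)=\int\wt\theta(V_{<\beta})\,d\beta .
$$
So semistability implies minimality. Conversely, given $Y\subset V$, present $L$ with blocks $Y$ and $V/Y$. The weight $(-t,0)$ is admissible for small $t>0$, and changes $\Theta$ by $t\wt\theta(Y)$.

(2) Given $Y\subset X$, choose configurations for $Y$ and $X/Y$, and rescale the first by $q^{-t}$. For large $t$ they have an extension which is a lattice in $\wt X$, with $\Theta=t\theta(Y)+\text{const}$. Since $\Theta$ is bounded above, $\theta(Y)\le0$.

(3) We first show that $\wt X$ is $\wt\theta$-semistable for large $H$. Suppose $\wt\theta(Y)>0$ for some $Y\subset\wt X$. Give the subobjects of $X_a$ the metric $r(A+B)-r(A\cap B)$. Let $\tau$ be the sum, over all columns, of the distances from $Y_{j-1}$ to $Y_j$. In each strip, let $Y_a^*$ be a $Y_j$ with largest $d$. Then
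$$
0<\wt\theta(Y)\le\theta(Y^*)-(H-\max|h_a|)\,\tau .
$$
For $H>\max|h_a|$ this gives $\theta(Y^*)>0$. So the $Y^*_a$ lie in a bounded set depending only on $X$, and they do not form a subrepresentation. Hence some arrow has nonzero image $Y^*_a\to X_{a'}/Y^*_{a'}$. The rank of this image is at least some $c(X)>0$, and at most $2\tau$. As $\theta(Y^*)\le C(X)$, this is impossible for large $H$.

Now take any configuration, with reduction $V$. Let $\mu(V)<\infty$ be the supremum of $\wt\theta$ on subrepresentations. We claim that a bound on $\mu(V)$ bounds all spanned subrepresentations with $\wt\theta\ge0$.

At a main vertex $v$, take a subobject realizing $d^+(V_v)$. Its quotients have $d\ge0$, so it generates a subrepresentation with $\wt\theta\ge\ell_vd^+(V_v)-C$. Thus $V_v$ is bounded. The subobjects $(V_{j-1})_{<\beta}$ and $(V_j)^{\ge\beta}$ have classes adding up to $[X_a]$, so they are bounded. The sink $V_{j\beta}$ is an extension of the two quotients, so it is bounded too. Finally, $\wt\theta(Y)\ge0$ bounds $d(Y_v)$ below at each main vertex. This proves the claim.

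In particular, $\mu(V)$ is attained. Maximizers are spanned, and we choose one, $Y$, of least total rank. Suppose $\mu(V)>0$. Then $Y$ does not lift, because $\wt X$ is semistable. So Lemma~\ref{lem move} gives a lattice whose reduction is a non-split extension
$$
0\to V/Y\to V'\to Y\to0 .
$$
Both ends are spanned, so this lattice is again a configuration.

Subrepresentations of $V/Y$ have $\wt\theta\le0$, and proper subrepresentations of $Y$ have $\wt\theta<\mu(V)$. Hence $\mu(V')\le\mu(V)$. In case of equality, every maximizer in $V'$ surjects onto $Y$, with nonzero kernel since the extension does not split. So the pair ($\mu$, minus the total rank of $Y$) decreases lexicographically. By the claim it ranges over a finite set. We therefore reach $\mu=0$, and conclude by (1).
\end{proof}

Fix a configuration. We assign to a strand of weight $\beta$ in column $j$ the \emph{height} $\xi_j(\beta)$. A subobject or quotient $Y$ of $V_j=\ol L_j$ inherits a filtration from each adjacent column. Set
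$$
\hgt^-(Y)=\sum_\beta\xi_j(\beta)\,r(\gr_\beta Y),\qquad \hgt^+(Y)=\sum_\beta\xi_{j+1}(\beta)\,r(\gr_\beta Y),
$$
using column $j$ in the first sum and column $j+1$ in the second. At the ends use the height of the marked point: $\hgt^-=0$ for $j=0$, and $\hgt^+=hr$ for $j=n$. Define
$$
D(Y)=\ell_j\,d(Y)-\hgt^+(Y)+\hgt^-(Y).
$$
This is invariant under vertical translations and half-turns of the strip. A family of subobjects $Y_v\subset V_v$ at the main vertices is \emph{closed} if the arrows of $\Lambda$ preserve it.

Let $\varepsilon$ be the largest $\kappa_{j\beta}$ for which $\beta$ is the weight of a strand in column $j$, or $0$ if there is none. Put $\eta=2\varepsilon\sum_vr(V_v)$.

\begin{lemma}\label{lem EL}
If $L$ minimizes $\Phi$, then every closed family satisfies
\begin{equation}\label{EL}
\sum_vD(Y_v)\le\eta,\qquad\sum_vD(V_v/Y_v)\ge-\eta .
\end{equation}
Conversely, if $\sum_vD(Y_v)\le0$ for every closed family, then $L$ minimizes $\Phi$.
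\end{lemma}

\begin{proof}
Let $Y$ be the spanned subrepresentation generated by a closed family. The images of $Y_{j-1}$ and $Y_j$ in $V_{j\beta}$ are their parts of weight $\ge\beta$ and $\le\beta$. They can meet only inside $\gr_\beta Y_{j-1}\cap\gr_\beta Y_j$. Hence $2r(Y_{j\beta})-r(Y_{j-1})-r(Y_j)$ exceeds
$$
\sum_\gamma\sgn(\gamma-\beta)\big(r(\gr_\gamma Y_{j-1})-r(\gr_\gamma Y_j)\big)
$$
by an amount between $0$ and $r(\gr_\beta Y_{j-1})+r(\gr_\beta Y_j)$. Summing with the coefficients $\kappa_{j\beta}$ gives
$$
\wt\theta(Y)\le\sum_vD(Y_v)\le\wt\theta(Y)+\eta .
$$
Now apply Proposition~\ref{prop KN}(1). For quotients, note that $\sum_vD(V_v)=\theta(X)=0$.
\end{proof}

\begin{lemma}\label{lem VI}
If $L$ minimizes $\Phi$, then every configuration $L'$ satisfies
$$
P(L')-P(L)+\sum_j\int\xi_j(b_j)\,(b'_j-b_j)\ \ge\ -\varepsilon\sum_j\int|b'_j-b_j| .
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem convex}, the lattices $[L_j,L'_j]_t$ form a configuration, with action at most
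$$
(1-t)P(L)+tP(L')+\sum_j\int f_j\big((1-t)b_j+tb'_j\big).
$$
This equals $\Phi(L)$ at $t=0$, so its right derivative there is nonnegative.
\end{proof}

\section{Convexity: the limiting graph}\label{sect limit}

Consider a configuration satisfying~\eqref{EL} for some $\eta\ge0$. From now on we index filtrations by height. To column $j$, with strands $F$ of heights $y_F$, we attach the convex function
$$
u_j(y)=\sum_Fr(F)\,(y-y_F)_+ .
$$
Let $Y$ be a subobject or quotient of an adjacent $V_v$, and let $\hgt(Y)$ be computed in column $j$. Then
\begin{equation}\label{legendre}
\hgt(Y)\ge y\,r(Y)-u_j(y).
\end{equation}
Equality holds exactly when $\gr Y$ contains all of each strand below $y$ and nothing of the strands above $y$.

\begin{lemma}\label{lem support}
Let $V=V_j$ lie between columns $j$ and $j+1$, and let $\ell=\ell_j$.
\begin{enumerate}
\item If $V_{<y}\subset Y\subset V_{\le y}$, then for all $y'$,
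$$
u_j(y')\ge u_{j+1}(y)+r(Y)(y'-y)+\ell\,d(Y)-\eta .
$$
\item If $V^{>y}\subset Y\subset V^{\ge y}$ and $Q=V/Y$, then for all $y'$,
$$
u_{j+1}(y')\ge u_j(y)+r(Q)(y'-y)-\ell\,d(Q)-\eta .
$$
\end{enumerate}
Suppose $\eta=0$, and $y,y'$ avoid the strands of their columns. Then equality in (1) implies that $Y\to V/V^{>y'}$ is invertible. Equality in (2) implies that $V_{<y'}\to Q$ is invertible.
\end{lemma}

\begin{proof}
By~\eqref{EL} we have $D(Y)\le\eta$ in (1), and $D(Q)\ge-\eta$ in (2). Apply~\eqref{legendre} in both columns. It is an equality at $y$, and its equality case at $y'$ gives the last assertions.
\end{proof}

\begin{lemma}\label{lem ray}
Draw two strips side by side, glued along a lower ray whose marked point has height $0$. For $y,y'\le0$, the inequalities of Lemma~\ref{lem support} hold for the two columns adjacent to the ray, with $\ell$ the distance between them and $C\eta$ in place of $\eta$. The constant $C$ depends only on the ratio of their distances to the ray.

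If $\eta=0$, the heights $y,y'<0$ avoid the strands, and equality holds in (1), then the arrow $\alpha:V\to V'$ induces an isomorphism $Y\to V'/V'^{>y'}$.
\end{lemma}

\begin{proof}
Number the left and right columns $0$ and $1$. Let $\ell',\ell''$ be their distances to the ray.

For (1), put $K=Y\cap\ker\alpha$. The family consisting of $K$ alone is closed, so $\ell''d(K)\le y\,r(K)+\eta$. The family $(Y,\alpha Y)$ is closed by the relations of $\Lambda$, so $D(Y)+D(\alpha Y)\le2\eta$. With~\eqref{legendre} this gives
$$
u_0(y')\ge u_1(y)+r(Y)(y'-y)+\ell\,d(Y)-\big(y'r(K)+\ell'd(K)\big)-2\eta .
$$
The term in parentheses is at most $\eta\ell'/\ell''$. In the equality case it is negative unless $K=0$. So $K=0$, and~\eqref{legendre} is an equality for $\alpha Y$.

For (2), let $B$ be the image of $V$ in the quotient $Q$ of $V'$. The second half of~\eqref{EL} gives $\ell'd(Q/B)\ge-y\,r(Q/B)-\eta$ and $D(Q)+D(B)\ge-2\eta$. Hence
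$$
u_1(y')\ge u_0(y)+r(Q)(y'-y)-\ell\,d(Q)+\big(\ell''d(Q/B)-y'r(Q/B)\big)-2\eta ,
$$
and the term in parentheses is at least $-\eta\ell''/\ell'$.

If a side is glued to itself, the two subobjects in each case lie at a single vertex. Their sum and intersection are then both closed. The bounds by $2\eta$ follow from the inequality $D(A)+D(A')\le D(A+A')+D(A\cap A')$, which holds because the rank of the intersection with a fixed subobject satisfies it.
\end{proof}

We treat an unglued ray as glued to an auxiliary strip carrying the zero object. Applying half-turns gives the same lemmas for upper rays and the functions $u^+_j(y)=\sum r(F)(y_F-y)_+$.

Now assume that $X$ is $\theta$-semistable, and fix $H>\max(H(X),\,2\sum|h_a|)$. For $N\ge2$ we define the $N$th \emph{fine mesh}. Cut each strip into $N$ equal slabs and put the columns at their midpoints. Let $\area_j(y)$ be the signed area in the $j$th slab between the diagonal and the height $y$. Put
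$$
\kappa=HN^{-4},\qquad f_j(b)=\kappa\sum_{l=1}^{N^4}\big|b-\area_j(-H+(2l-1)\kappa)\big| .
$$
Let $L^N$ be a minimizer. Then $\eta=O(N^{-3})$, and all heights lie in $[-H,H]$. A strand of height $y\in(-H,H)$ has weight
\begin{equation}\label{weight}
\beta=\area_j(y)+O(\kappa/N).
\end{equation}

\begin{prop}\label{prop limit}
The strands of all the $L^N$ form a bounded set. Along a subsequence, the functions $(c_j,y)\mapsto u_j(y)$ converge locally uniformly on each strip to a maximum $u$ of finitely many affine functions. Its corner locus $G$ has the following properties.
\begin{enumerate}
\item It is a finite union of non-vertical segments in $|y|<H$, none ending on an unglued ray. As we cross an edge upward, the gradient of $u$ jumps by $(-d_e,r_e)$, where $r_e>0$ and $d_e/r_e$ is the slope of the edge.
\item Across a glued lower ray, $u$ is continuous, and locally affine away from $G$.
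\item The strands, placed at their points $(c_j,y_F)$, approach $G$ uniformly. In any column at a fixed distance from the vertices and sides, the strands near an edge $e$ have total charge $r_e+id_e$ for large $N$.
\end{enumerate}
\end{prop}

\begin{proof}
All constants will be independent of $N$. A \emph{cut} of column $j$ at height $y$ is an initial segment of its strands, containing those below $y$ and none above $y$. It defines a subobject of $V_{j-1}$ and a quotient of $V_j$, with the same class $\gamma$. Applying Lemma~\ref{lem support} on both sides gives
\begin{equation}\label{sandwich}
\frac{u_j(y)-u_{j-1}(y)}{c_j-c_{j-1}}-O(N^{-2})\ \le\ -d(\gamma)\ \le\ \frac{u_{j+1}(y)-u_j(y)}{c_{j+1}-c_j}+O(N^{-2}).
\end{equation}
By Lemma~\ref{lem ray}, this persists across a lower ray when $y$ is not above the marked point. So the difference quotients increase with $j$, up to a total error $O(1/N)$. Those in a given strip are then bounded below by their average over its left neighbor, which is bounded.

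When $y$ is above the left marked point, we argue in the same way with $u^+$ and the upper ray. The difference quotients of $u^+-u$ equal $d(X_a)+O(N^{-2})$, because $|D(V_j)|\le\eta$ for $0<j<N$. Arguing likewise on the right, we find that all the difference quotients are bounded, including those across rays. So $d(\gamma)$ is bounded for all cuts.

Apply Lemma~\ref{lem support} again with $y'=y$, now with $Y$ between two consecutive cuts. This bounds $d^+$ on each strand, so the strands are bounded. Their ranks are therefore bounded away from zero, and the classes of cuts lie in a finite set $\mathcal N\subset\Gamma$.

Next apply Lemma~\ref{lem support} at the points where the segment from $(c_j,y)$ to $(c_k,y')$ meets the columns. Along it, successive increments of $u$ decrease by at most $2\eta$. Thus a cut $\gamma$ at $(c_j,y)$ satisfies
\begin{equation}\label{supporting}
u_k(y')\ge u_j(y)-d(\gamma)(c_k-c_j)+r(\gamma)(y'-y)-N^2\eta .
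\end{equation}
By Arzel\`a--Ascoli, a subsequence converges to some $u$. By~\eqref{supporting}, at every point $u$ has a supporting affine function with gradient $(-d(\gamma),r(\gamma))$, $\gamma\in\mathcal N$. So $u$ is a maximum of finitely many such functions.

By~\eqref{generic}, the number $r(\gamma)$ determines $d(\gamma)$. Hence $u$ has no corner along a vertical segment. It is continuous across lower rays, since the difference quotients there are bounded, and the same argument excludes a corner along them. This proves (2). Together with its half-turn, it shows that $G$ avoids the unglued rays.

Consider the chain of strips glued to a given one along lower rays. Each strip occurs in it at most twice. So any $y<-2\sum|h_a|$ lies below all of its marked points. By~\eqref{sandwich}, the function $u(-,y)\ge0$ is convex along the whole chain. It vanishes at both ends, hence identically. With the half-turned statement, this places $G$ in $|y|<H$ and completes (1).

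For (3), the measures $\partial_y^2u_j$ converge weakly, and their atoms have mass bounded away from zero. So the strands approach $G$. At a fixed distance from $G$ and the sides, \eqref{supporting} and the finiteness of $\mathcal N$ force $(-d(\gamma),r(\gamma))$ to equal the gradient of $u$ for large $N$.
\end{proof}

\section{Full correspondence}

Suppose we are given a graph as in Definition~\ref{defn network}(1), contained in $|y|<H$. Put a column $\hat c_k$ at the midpoint of each slab, and let $y_e$ be the height of the edge $e$ at its column. Within a slab, $y_e$ and $b_e$ both increase strictly from one edge to the next. So for every small $\varepsilon>0$, there is a mesh of height $H$ with these columns such that
$$
\xi_k(b_e)=y_e,\qquad\kappa_{k,b_e}=\varepsilon\qquad\text{for all edges $e$.}
$$
Indeed, we need only choose a suitable nondecreasing step function $\xi_k$ from $-H$ to $H$. We call such a mesh \emph{adapted} to the graph.

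Let $X$ be $\theta$-semistable, and let $G$ be the graph of Proposition~\ref{prop limit}. Draw the vertical lines through its vertices, and cut each resulting interval into three slabs. Make the slabs at the sides so thin that an edge ending on a ray stays strictly above or below the marked point throughout its slab. For the $k$th slab, let $y^G_k$ and $b^G_k$ be the nondecreasing functions on $[0,r(X_a)]$ which equal $y_e$ and $b_e$ on an interval of length $r_e$.

\begin{prop}\label{prop exact}
There is a configuration for these columns, with $b_k=b^G_k$ for all $k$, which satisfies~\eqref{EL} with $\eta=0$ for the heights $y_e$.
\end{prop}

\begin{proof}
Fix an adapted mesh, with action $\Phi$, and call its configurations \emph{coarse}. Let $b^N_j$ and $y^N_j$ be the weight and height functions of $L^N$. For coarse and fine configurations respectively, set
$$
J(L)=P(L)+\sum_k\int y^G_k\,b_k,\qquad J^N(L)=P(L)+\sum_j\int y^N_j\,b_j .
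$$
Then $\Phi=J+\Pi+C_0$, where $C_0=\sum_k\int\big(f_k(b^G_k)-y^G_kb^G_k\big)$ and
$$
\Pi(L)=\sum_k\int\big(f_k(b_k)-f_k(b^G_k)-y^G_k(b_k-b^G_k)\big)\ \ge\ \varepsilon\sum_k\int|b_k-b^G_k| .
$$
By Proposition~\ref{prop limit}, the functions $y^N_j$ approach the height function of $G$ at $c_j$ in $L^1$, uniformly in $j$. By~\eqref{weight}, we have $b^N_j=O(1/N)$, and the sum of the $b^N_j$ over the fine columns in the $k$th slab tends to $b^G_k$ in $L^1$.

\emph{From coarse to fine.} Given a coarse configuration $L'$, form a fine one by repeating its lattices, with jumps only at the fine columns nearest to the $\hat c_k$. The value of $J^N$ on it tends to $J(L')$. The error in Lemma~\ref{lem VI} is $O(\kappa)$, so
\begin{equation}\label{up}
J^N(L^N)\le J(L')+o(1).
\end{equation}

\emph{From fine to coarse.} Let $\hat L^N$ be the coarse configuration formed by the lattices of $L^N$ nearest to the lines $x_k$. By Lemma~\ref{lem convex}(3),
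$$
\Phi(\hat L^N)\le P(\hat L^N)+\sum_k\int f_k(b^G_k)+o(1).
$$
On the other hand, \eqref{vol} gives
$$
J^N(L^N)-P(\hat L^N)=\sum_k\ \sum_{j}\ \sum_F\beta_F\big(r(F)\,y_F+(\hat c_k-c_j)\,d(F)\big).
$$
Here $j$ runs over the fine columns of the $k$th slab, and $F$ over the strands of column $j$, with weights $\beta_F$ and heights $y_F$.

Each fine column contributes $O(1/N)$, since the strands are bounded. Away from the vertices and sides, group the strands by the nearby edge $e$, whose height at $x$ we denote by $y_e(x)$. By Proposition~\ref{prop limit} and~\eqref{weight}, the group contributes
$$
\area_j(y_e(c_j))\big(r_e\,y_e(c_j)+(\hat c_k-c_j)\,d_e\big)+o(1/N).
$$
As $e$ has slope $d_e/r_e$, the second factor equals $r_e\,y_e(\hat c_k)$. So the whole sum tends to $\sum_k\int y^G_kb^G_k$, and
\begin{equation}\label{down}
\Phi(\hat L^N)\le J^N(L^N)+C_0+o(1).
\end{equation}

Now let $L$ minimize $\Phi$, as provided by Proposition~\ref{prop KN}(3). By~\eqref{up} and~\eqref{down}, we have $J(L)+\Pi(L)\le J(L')$ for every coarse $L'$. Thus $\Pi(L)=0$, so that $b_k=b^G_k$, and $L$ minimizes $J$. It follows that $L$ minimizes the action of every adapted mesh. Apply Lemma~\ref{lem EL} and let $\varepsilon\to0$.
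\end{proof}

\begin{thm}\label{main thm}
A nonzero object $X\in\cF$ is $\sigma_S$-semistable of phase $\phi$ if and only if it is represented by a spectral network of phase $\phi$. In this case $Z_S(X)=\sum_ez_eZ(F_e)$.
\end{thm}

\begin{proof}
The formula is Lemma~\ref{lem vertex}. Under either hypothesis, $Z_S(X)$ is nonzero of phase $\phi$. So we may assume $\phi=0$ and~\eqref{generic}. Under either hypothesis, $X$ is then a representation in $\cA_\bK$ with $\theta(X)=0$. By Proposition~\ref{prop stab}, we must compare networks with $\theta$-semistability.

\emph{Semistable objects are networks.} Take $L$ as in Proposition~\ref{prop exact}. Its strands are indexed by the edges of $G$. The strand $F_e$ has weight $b_e$ and rank $r_e$, so $u_k(y)=u(\hat c_k,y)$. Proposition~\ref{prop apartment} supplies the presentations required in Definition~\ref{defn network}(3). It remains to check the labels and locality.

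Let $k-1,k,k+1$ be the three slabs of an interval without vertices. Choose heights in their columns which lie in one component of the complement of $G$. Let $\gamma$ be the corresponding cut of column $k$. On this component $u$ is affine, with $\partial_yu=r(\gamma)$. The two parts of Lemma~\ref{lem support}, with $\eta=0$, give
$$
d(\gamma)\le-\partial_xu\le d(\gamma).
$$
So both are equalities. This proves locality on the two lines between these slabs. Consequently, the labels along an edge are isomorphic in the three slabs, and $Z(F_e)=r_e+id_e$.

Now apply Lemma~\ref{lem support}(1) with $y,y'$ the heights of one edge $e$ in columns $k,k-1$. Equality holds for $Y=V_{<y}$. Subtracting this case, we get $d(F')\le(d_e/r_e)\,r(F')$ for every $F'\subset F_e$. Thus $F_e$ is semistable. Its phase is $\frac1\pi\arctan(d_e/r_e)=-\frac1\pi\arg z_e$, as required.

Finally, consider a point off $G$ on any other interior line, or on a glued lower ray. The function $u$ is affine on the adjacent regions of the two slabs, taken together. Choose heights $y,y'$ in these regions at the right and left columns. In the case of a ray we can take them negative, since the slabs are thin. The gradient of $u$ there is $(-d(Y),r(Y))$ for $Y=V_{<y}$. So equality holds in part (1) of Lemma~\ref{lem support} or Lemma~\ref{lem ray}, and locality follows.

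\emph{Networks are semistable.} The complexes of a network form a configuration for an adapted mesh. By Lemma~\ref{lem EL} and Proposition~\ref{prop KN}(2), it suffices to show that $\sum_vD(Y_v)\le0$ for every closed family.

Let $Y\subset V=\ol L_k$. Define $\hgt^\pm_0(Y)$ like $\hgt^\pm(Y)$, but with the heights of the edges taken on the line $x_k$. Since $F_e$ is semistable, $d(\gr_eY)$ is at most $r(\gr_eY)$ times the slope of $e$. Therefore
$$
D(Y)\le\hgt^-_0(Y)-\hgt^+_0(Y).
$$
On an interior line, the right side equals
$$
\int_\R\big(r(Y\cap V^{>y})-r(Y/(Y\cap V_{<y}))\big)\,dy ,
$$
which is nonpositive by locality. On the left side of a strip it equals
$$
\int_{y<0}r(Y\cap V_{<y})\,dy-\int_{y>0}r(Y/(Y\cap V_{<y}))\,dy .
$$
The first term belongs to the outgoing ray and the second to the incoming ray. The right side of a strip is the same after a half-turn. Unglued rays contribute zero. Along a glued ray, locality shows that the arrow embeds $Y\cap V_{<y}$ in $Y'/(Y'\cap V'^{>y})$. So the two contributions of each gluing have nonpositive sum, and the proof is complete.
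\end{proof}

\begin{remark}
All the terms $z_eZ(F_e)$ lie on one ray. So the mass of a semistable object is the total length of its network, with each edge weighted by the mass of its label.
\end{remark}

\end{document}
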